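# Dar's conjecture via area measures of log-concave functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Dar's 1999 strengthening of the Brunn–Minkowski inequality for all convex bodies in all dimensions. It was previously known in the plane and in special cases. The proof extends the functional Minkowski inequality of Colesanti and Fragalà to an area measure split into two parts. As a consequence, the optimal constant in the Figalli–Maggi–Pratelli stability inequality for convex bodies lies between $8(n^2-1)$ and $8n^2$, and equals $8n^2$ for even $n$.

## 1. Introduction

A convex body is a compact convex set with nonempty interior. For convex bodies $K,L\subset\mathbb R^n$ put
$$M(K,L)=\max_{v\in\mathbb R^n}|K\cap(L+v)|.$$
Our main result is the inequality conjectured by Dar [10].

**Theorem 1.** *For all $n\ge1$ and all convex bodies $K,L\subset\mathbb R^n$,*
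$$|K+L|^{1/n}\ \ge\ M(K,L)^{1/n}+\left(\frac{|K|\,|L|}{M(K,L)}\right)^{1/n}.$$

Since $M(K,L)\le\min(|K|,|L|)$, this strengthens the Brunn–Minkowski inequality. Equality holds for homothetic bodies, and also for $K=K_1\times rK_2$, $L=rK_1\times K_2$. We do not classify the equality cases.

Let $\mathcal A(K,L)=\min_v|K\triangle(\lambda L+v)|/|K|$, where $\lambda^n=|K|/|L|$. Let $\gamma=\max(|K|/|L|,|L|/|K|)$.

**Corollary 2.** *For convex bodies $K,L\subset\mathbb R^n$, the inequality*
$$|K+L|^{1/n}\ge\big(|K|^{1/n}+|L|^{1/n}\big)\Big(1+\frac{\mathcal A(K,L)^2}{C_n\,\gamma^{1/n}}\Big)\tag{1}$$
*holds with $C_n=8n^2$. This constant is optimal for even $n$. For odd $n$ it cannot be lowered below $8(n^2-1)$.*

### Previous results

Dar [10] verified some special cases of Theorem 1. Xi and Leng [22] proved it for $n=2$, and Xi [21] gave a short planar proof in September 2026. To my knowledge it was open in every dimension $n\ge3$, even for symmetric bodies; see [1, 21]. The related logarithmic Brunn–Minkowski inequality was recently proved for symmetric bodies [17] and for centered bodies [16]. We do not use those theorems.

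Inequality (1), with some constant $C_n$, is due to Figalli, Maggi and Pratelli [13]. Segal [20] obtained $C_n=O(n^7)$ and observed that Dar's conjecture would give $O(n^2)$. Harutyunyan [14] conjectured that $n^2$ is the correct order. An estimate of Kolesnikov and Milman, combined with bounds on the Kannan–Lovász–Simonovits constant, gives order $n^5$ up to at most logarithmic factors; see [1].

### A Minkowski inequality for a split area measure

All random vectors below have finite second moments. Write $h(X)=-\int p\log p$ if $X$ has density $p$, and $h(X)=-\infty$ if it has none. Taking suprema over all couplings of the two given laws, define
$$S(X,Y)=\sup h(X+Y),\qquad \mathcal C(U,X)=\sup\mathbb E\langle U-\mathbb EU,\,X-\mathbb EX\rangle .$$

Let $Z$ have log-concave density $e^{-W}$. Colesanti and Fragalà [6] identified the law of $\nabla W(Z)$ as the *area measure* of $e^{-W}$: it represents the first variation of total mass. Their functional Minkowski inequality says that, for suitable convex $v$,
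$$\mathbb E\,v^*(\nabla W(Z))\ge\log\int e^{-v}+n-h(Z).$$
By Kantorovich duality (compare Santambrogio [19]), this takes the form
$$h(Z)-n+\mathcal C(\nabla W(Z),X)\ge h(X).\tag{2}$$

We split $W=f+g$ and test the two parts of $\nabla W$ against different random vectors. Put $H(s)=-s\log s-(1-s)\log(1-s)$.

**Theorem 3.** *Let $f,g:\mathbb R^n\to\mathbb R$ be convex with Lipschitz gradients, and let $W=f+g$ be strongly convex. Let $Z$ have density proportional to $e^{-W}$. Let $s\in(\frac12,1)$ and $\delta=2s-1$. Then for all $X,Y$ with log-concave densities,*
$$S(X,Y)+\delta\Big[h(Z)-n+\mathcal C(\nabla f(Z),X)+\mathcal C(\nabla g(Z),Y)\Big]\ge s\,h(X)+s\,h(Y)+nH(s).$$

The case $g=0$, $Y=\frac{s}{1-s}X$ is (2). To obtain Theorem 1, we let $e^{-f}$ and $e^{-g}$ approximate the indicators of $K$ and of the optimal translate of $L$. Optimality of the translate says that each part of the area measure has barycenter zero.

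The analytic core of the proof is the following statement.

**Proposition 4.** *For $f,g,Z$ as in Theorem 3, the matrix $P$ with entries $P_{ij}=\operatorname{Cov}(\partial_if(Z),Z_j)$ has an eigenvalue whose real part lies in $[0,1]$.*

Such an eigenvalue provides a direction in which $X$, $Y$ and $Z$ can be split simultaneously, without increasing the average deficit to second order. A minimization argument then reduces Theorem 3 to quadratic $f$ and $g$.

**Sources of ideas.** The splitting is modeled on the Hadwiger–Ohmann bisection proof of the Brunn–Minkowski inequality and on Eldan's stochastic localization [11]. Proposition 4 uses moment coordinates, that is, the solution by Cordero-Erausquin and Klartag [8] of the Minkowski problem for the area measure. Hessian bounds in these coordinates go back to Klartag [15], and the Stein kernel is Fathi's [12]. Lemma 7 is in the spirit of the sum-of-squares computation of [17], reproduced in [16]. That computation concerns Hessians of scalar functions. We need a different identity, for symmetrized derivatives of arbitrary vector fields.

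## 2. Standard facts

Constants $c,C>0$ may depend on $n$ and on the fixed data. "Isotropic" means centered with identity covariance. We write $\mathcal W_2$ for the quadratic Wasserstein distance.

**(F1)** (Caffarelli [4].) Let $e^{-V_0},e^{-V_1}$ be probability densities on $\mathbb R^n$ with $\nabla^2V_0\le bI$ and $\nabla^2V_1\ge aI$, where $a,b>0$. The Brenier map from the first to the second is $\sqrt{b/a}$-Lipschitz.

**(F2)** Let $\mu=e^{-W}dx$ be a probability measure with $W$ strongly convex. The Brascamp–Lieb inequality [2] states that $\operatorname{Var}_\mu u\le\mathbb E_\mu\langle(\nabla^2W)^{-1}\nabla u,\nabla u\rangle$. Talagrand's inequality [18] gives, for any probability measure $\rho\mu$,
$$\mathcal W_2(\rho\mu,\mu)^2\le C\,\mathbb E_\mu[\rho\log\rho]\le C\,\mathbb E_\mu(\rho-1)^2.$$

Both (F1) and (F2) extend to potentials with Lipschitz gradient by mollification.

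**(F3)** Every sequence of isotropic log-concave densities on $\mathbb R^n$ has a subsequence converging almost everywhere to such a density, with a common bound $Ce^{-c|x|}$ (see, for example, [9]). Moments and entropies then converge.

**(F4)** By Cauchy–Schwarz,
$$|\mathcal C(U,X)-\mathcal C(U',X)|\le \mathcal W_2(U,U')\sqrt{\operatorname{tr}\operatorname{Cov}X},$$
and likewise in the second argument. If $U$ has a density and $X$ is not constant, then $\mathcal C(U,X)>0$. Indeed, by Brenier's theorem $X$ is a function of $U$ in the unique optimal coupling, so the independent coupling is not optimal.

## 3. Proof of Proposition 4

In Lemmas 5–8, $\mu=e^{-W}dx$ is an isotropic probability measure, $W$ is smooth, and $\alpha I\le\nabla^2W\le\beta I$ with $\alpha>0$. Expectations are with respect to $\mu$, and repeated indices are summed. The adjoint of $\partial_j$ in $L^2(\mu)$ is $\partial_j^*u=u\,\partial_jW-\partial_ju$.

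### 3.1. Moment coordinates

**Lemma 5.** *There are a smooth symmetric matrix field $\tau=(\tau^{ij})$ and a smooth map $y:\mathbb R^n\to\mathbb R^n$ such that:*

- *(a) $\beta^{-1}I\le\tau\le\alpha^{-1}I$ and $|\nabla\tau(x)|\le C(1+|x|)$;*
- *(b) $\partial_j^*\tau^{ij}=x^i$;*
- *(c) $\tau^{kl}\partial_l\tau^{ij}$ is symmetric in $i,j,k$;*
- *(d) $\nabla y=\tau^{-1}$.*

*Proof.* Let $\mathcal K$ be the set of convex functions $\psi$ with $\psi(0)=0$, $\nabla\psi(0)=0$ and $\beta^{-1}I\le\nabla^2\psi\le\alpha^{-1}I$ in distributions. It is convex, and compact under locally uniform convergence.

For $\psi\in\mathcal K$, let $\nabla\tilde\psi$ be the Brenier map from the probability measure proportional to $e^{-\psi}$ to $\mu$. Applying (F1) to this map and to its inverse gives $\beta^{-1}I\le\nabla^2\tilde\psi\le\alpha^{-1}I$. Let $y_0$ be the minimum point of $\tilde\psi$, and set $\Theta\psi=\tilde\psi(\cdot+y_0)-\tilde\psi(y_0)\in\mathcal K$.

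Since $\int\nabla\tilde\psi\,e^{-\psi}=0$, the vectors $\nabla\tilde\psi(0)$ are bounded uniformly in $\psi$. The Arzelà–Ascoli theorem and uniqueness of Brenier maps therefore show that $\Theta$ is continuous. By the Schauder–Tychonoff theorem it has a fixed point $\psi$. For this $\psi$,
$$\int\nabla\psi(y-y_0)e^{-\psi(y)}dy=0=\int\nabla\psi(y)e^{-\psi(y)}dy .$$
Pairing the difference with $y_0$ and using strong convexity gives $y_0=0$. Adding a constant to $\psi$, we obtain $\varphi$ such that $\nabla\varphi$ pushes $e^{-\varphi}dy$ forward to $\mu$.

The map $\nabla\varphi$ is bi-Lipschitz, so $\varphi$ is an Alexandrov solution of
$$\det\nabla^2\varphi=e^{\rho},\qquad\rho=W(\nabla\varphi)-\varphi .$$
The Hessian bounds show that $\rho$ is bounded and that $|\nabla\rho(y)|\le C(1+|y|)$.

Fix $y_1$ and put $r=(1+|y_1|)^{-1}$. Let $\varphi_r(z)$ be $r^{-2}\varphi(y_1+rz)$ minus its tangent function at $z=0$. On the unit ball, $\varphi_r$ has the same Hessian bounds as $\varphi$. It solves a Monge–Ampère equation whose right side is Lipschitz, uniformly in $y_1$. Caffarelli's interior estimate [3] gives uniform interior $C^{2,1/2}$ bounds.

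The function $\rho(y_1+rz)$ is then uniformly $C^{1,1/2}$ on a smaller ball, and Schauder estimates give uniform $C^3$ bounds for $\varphi_r$ near $0$. Thus $|\nabla^3\varphi(y_1)|\le C(1+|y_1|)$. Further bootstrapping shows that $\varphi$ is smooth.

Set $y=(\nabla\varphi)^{-1}$ and $\tau=\nabla^2\varphi\circ y$. Then (a) and (d) hold. Property (c) holds because $\tau^{kl}\partial_l\tau^{ij}=\varphi_{ijk}\circ y$. Finally, for $u\in C_c^\infty$,
$$\mathbb E[\tau^{ij}\partial_ju]=\int\partial_{y_i}(u\circ\nabla\varphi)\,e^{-\varphi}\,dy=\mathbb E[x^iu],$$
which is (b). ∎

### 3.2. An elliptic system

For a vector field $u$, write $D(u)_{ij}=\partial_iu_j$ and $B(u)=\frac12(D(u)+D(u)^T)$.

**Lemma 6.** *Let $A$ be a constant symmetric matrix. There is a smooth $w\in H^1(\mu;\mathbb R^n)$ such that, with $D=D(w)$, $B=B(w)$ and $R=\tau B\tau$,*
$$\mathbb E\operatorname{tr}(R\,D(u))=\mathbb E\langle Ax,u\rangle\qquad\text{for all }u\in H^1(\mu;\mathbb R^n).\tag{3}$$
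*In particular $\partial_j^*R^{ij}=(Ax)^i$. Moreover,*
$$\mathbb E\operatorname{tr}(A\tau D)=\mathbb E\operatorname{tr}(\tau D\tau B),\qquad\mathbb E\operatorname{tr}(A\tau B)=\operatorname{tr}A^2.\tag{4}$$

*Proof.* We first prove a weighted Korn inequality (compare [5]). Let $u\in C_c^\infty(\mathbb R^n;\mathbb R^n)$ and $\omega=D(u)-B(u)$. Then $\partial_k\omega_{ij}=\partial_iB(u)_{jk}-\partial_jB(u)_{ik}$. Hence, for scalar $v\in C_c^\infty$,
$$\mathbb E[\omega_{ij}\,\partial_k^*\partial_kv]=\mathbb E\big[B(u)_{jk}\,\partial_i^*\partial_kv-B(u)_{ik}\,\partial_j^*\partial_kv\big].$$
The commutation rule $\partial_k\partial_j^*=\partial_j^*\partial_k+\partial_j\partial_kW$ gives, for each $i$,
$$\sum_k\mathbb E(\partial_i^*\partial_kv)^2\le\mathbb E\big[\beta|\nabla v|^2+|\nabla^2v|^2\big]\le\frac\beta\alpha\,\mathbb E\Big(\sum_k\partial_k^*\partial_kv\Big)^2 .$$
The functions $\partial_k^*\partial_kv$ are dense among mean-zero functions in $L^2(\mu)$ [7]. Therefore
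$$\operatorname{Var}\omega_{ij}\le4(\beta/\alpha)\,\mathbb E|B(u)|^2.$$
This extends to $u\in H^1(\mu;\mathbb R^n)$ by density.

Together with the Poincaré inequality, this shows that the form $\mathbb E\operatorname{tr}(\tau B(w)\tau B(u))$ is coercive on the subspace $\{\mathbb Eu=0,\ \mathbb E\omega=0\}$. The Lax–Milgram theorem gives $w$ satisfying (3) for $u$ in that subspace. A complement consists of the fields $b+\Omega x$ with $\Omega$ antisymmetric. Both sides of (3) vanish on these fields, because $\mu$ is isotropic and $A,R$ are symmetric. This proves (3).

The system has smooth coefficients. It satisfies the Legendre–Hadamard condition, since $|\operatorname{sym}(\xi\otimes\eta)|^2\ge\frac12|\xi|^2|\eta|^2$. So $w$ is smooth by interior regularity.

By Lemma 5(b), the right side of (3) equals $\mathbb E\operatorname{tr}(A\tau D(u))$. Taking $u=w$ gives the first identity in (4). Taking $u=Ay$, for which $D(u)=\tau^{-1}A$, gives the second. ∎

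### 3.3. A sum of squares

Define the matrix fields
$$N=\tau(B+D),\qquad\tilde N=\tau D\tau B,$$
and write $N^k_i$ for the entry in row $k$ and column $i$. Define also
$$T_i^{jk}=\partial_iR^{jk}+\tau^{ja}\tau^{kb}\partial_a\partial_bw_i .$$
Let $|T|_\tau$ be the norm obtained by contracting lower indices with $\tau$ and upper indices with $\tau^{-1}$.

**Lemma 7.** *Pointwise,*
$$\partial_kR^{ij}\,\partial_jN^k_i-\partial_k\tau^{ij}\,\partial_j\tilde N^k_i=\tfrac12|T|_\tau^2,\tag{5}$$
*and $|\nabla R|\le C(|T|_\tau+|\nabla\tau||D|)$.*

*Proof.* Treat $w$ as a covector and $\tau$ as a contravariant tensor. Both sides of (5), and Lemma 5(c), are then invariant under constant linear changes of coordinates. So we may assume that, at the given point, $\tau=I$ and $B=\operatorname{diag}(b_1,\dots,b_n)$. At this point $c_{ijk}=\partial_k\tau^{ij}$ is fully symmetric.

For a fixed triple $(i,j,k)$ put, without summation,
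$$(p_1,p_2,p_3)=(\partial_j\partial_kw_i,\ \partial_i\partial_kw_j,\ \partial_i\partial_jw_k),\qquad(q_1,q_2,q_3)=c_{ijk}\,(b_i,b_j,b_k).$$
The product rule gives
$$\begin{aligned}
\partial_kR^{ij}&=\tfrac12(p_1+p_2)+q_1+q_2,\\
\partial_jN^k_i&=\tfrac12(3p_1+p_3)+q_1+\sum_ac_{jka}D_{ai},\\
\partial_j\tilde N^k_i&=p_1b_i+\sum_ac_{jka}D_{ai}b_i+\sum_aD_{ka}(c_{aij}b_i+\partial_jB_{ai}),\\
T_i^{jk}&=p_1+\tfrac12(p_2+p_3)+q_2+q_3 .
\end{aligned}$$

In the first product in (5), the terms containing an explicit $D$ sum to
$$\sum_{i,j,k,a}c_{jka}D_{ai}\big(\partial_kB_{ij}+c_{ijk}b_i+c_{ijk}b_j\big).$$
In the second product they have the same sum, as one sees by renaming $(i,j,k,a)$ as $(j,k,a,i)$ in the terms containing $D_{ka}$. These terms cancel. The left side of (5) is therefore
$$\sum_{i,j,k}\Big[\big(\tfrac12(p_1+p_2)+q_1+q_2\big)\big(\tfrac12(3p_1+p_3)+q_1\big)-p_1q_1\Big].$$

The sum of any monomial over $(i,j,k)$ is unchanged when the labels $1,2,3$ are permuted. Expanding, we find that both the last expression and $\frac12\sum(T_i^{jk})^2$ equal
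$$\sum_{i,j,k}\Big[\tfrac34p_1^2+\tfrac54p_1p_2+p_1q_1+3p_1q_2+q_1^2+q_1q_2\Big].$$
This proves (5).

The $3\times3$ matrix with diagonal entries $1$ and other entries $\frac12$ is invertible. So $p_1,p_2,p_3$ are fixed linear combinations of $T_i^{jk},T_j^{ik},T_k^{ij}$ and $q_1,q_2,q_3$. This gives the bound on $\nabla R$, since the coordinate change has bounded distortion by Lemma 5(a). ∎

**Lemma 8.** *The nonnegative function $Q=\operatorname{tr}(\tau B\tau B\tau\,\nabla^2W)$ satisfies $\mathbb EQ\le\operatorname{tr}A^2$.*

*Proof.* Let $\Sigma$ and $\Xi$ be smooth matrix fields, with $\Xi$ compactly supported. The commutation rule gives
$$\mathbb E\big[\partial_k(\partial_j^*\Sigma^{ij})\,\Xi^k_i\big]=\mathbb E\big[\operatorname{tr}(\Sigma\,\nabla^2W\,\Xi)+\partial_k\Sigma^{ij}\,\partial_j\Xi^k_i\big].$$
Let $0\le\chi\le1$ be a smooth cutoff, equal to $1$ for $|x|\le r$ and to $0$ for $|x|\ge2r$, with $|\nabla\chi|\le C/r$. Apply the identity to $(\Sigma,\Xi)=(R,\chi^2N)$ and to $(\tau,\chi^2\tilde N)$, and subtract. By cyclicity of the trace,
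$$\operatorname{tr}(R\,\nabla^2W\,N)-\operatorname{tr}(\tau\,\nabla^2W\,\tilde N)=Q.$$
Using Lemma 7, we obtain
$$\mathbb E\big[\chi^2(\operatorname{tr}AN-\operatorname{tr}\tilde N)\big]=\mathbb E\big[\chi^2(Q+\tfrac12|T|_\tau^2)\big]+\mathbb E\,\mathcal E,\tag{6}$$
where $\mathcal E=2\chi\,\partial_j\chi\,(\partial_kR^{ij}N^k_i-\partial_k\tau^{ij}\tilde N^k_i)$.

The bound on $\nabla R$ and Young's inequality give
$$|\mathcal E|\le\tfrac12\chi^2|T|_\tau^2+C\big(|\nabla\chi|^2+|\nabla\chi||\nabla\tau|\big)|D|^2 .$$
For $r\ge1$, Lemma 5(a) bounds the last term by $C|D|^2\mathbf 1_{\{|x|\ge r\}}$. Its expectation tends to $0$ as $r\to\infty$. By (4), the left side of (6) tends to $\operatorname{tr}A^2$. Fatou's lemma completes the proof. ∎

### 3.4. Conclusion

Mollifying $f$ and $g$ preserves their Hessian bounds, and the corresponding matrices $P$ converge. Since the spectrum is continuous, we may assume that $f,g$ are smooth. An affine change of variables replaces $P$ by a similar matrix, so we may also assume that $Z$ is isotropic.

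Integration by parts gives $\mathbb E[\nabla W\otimes x]=I$, so $\mathbb E[\nabla(f-g)\otimes x]=2P-I$. Take $A=P+P^T-I$ and $u=\nabla(f-g)$ in (3). Then
$$\operatorname{tr}A^2=\mathbb E\operatorname{tr}\big(R\,\nabla^2(f-g)\big).$$
Convexity of $f$ and $g$ gives $-\nabla^2W\le\nabla^2(f-g)\le\nabla^2W$. Diagonalize $\tau^{1/2}B\tau^{1/2}$ and apply $|b|\le\frac12(b^2+1)$ to its eigenvalues. This yields
$$\operatorname{tr}\big(R\,\nabla^2(f-g)\big)\le\tfrac12Q+\tfrac12\operatorname{tr}(\tau\nabla^2W).$$
Now $\mathbb E\operatorname{tr}(\tau\nabla^2W)=\mathbb E\langle x,\nabla W\rangle=n$. By Lemma 8, $\operatorname{tr}A^2\le\frac12\operatorname{tr}A^2+\frac n2$, so $\operatorname{tr}A^2\le n$.

Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $P$. In a unitary basis making $P$ triangular, the diagonal entries of $A$ are $2\operatorname{Re}\lambda_i-1$. Hence
$$\sum_i(2\operatorname{Re}\lambda_i-1)^2\le n,$$
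and at least one term is at most $1$. ∎

## 4. Proof of Theorem 3

Fix $\kappa\ge1$ and $\varepsilon>0$. For a symmetric matrix $F$, write $q_F(z)=\frac12\langle Fz,z\rangle$. A *configuration* is a tuple $(f,g,F,G,X,Y)$ such that:

- $F,G$ are positive semidefinite and $\Lambda=F+G$ is positive definite;
- $f-q_F$, $g-q_G$ and $\kappa q_\Lambda-W$ are finite convex functions, where $W=f+g$;
- $X,Y$ have log-concave densities.

In particular, $f$ and $g$ have Lipschitz gradients. With $Z$ distributed proportionally to $e^{-W}$, put
$$U_1=\nabla(f+\varepsilon W)(Z),\qquad U_2=\nabla(g+\varepsilon W)(Z),\qquad\Gamma=\operatorname{tr}(\Lambda\operatorname{Cov}Z),$$
$$\mathcal D=S(X,Y)-s\,h(X)-s\,h(Y)+\delta\big[h(Z)-n+\mathcal C(U_1,X)+\mathcal C(U_2,Y)\big].$$
By (F2), $\operatorname{Cov}Z\le\Lambda^{-1}$, so $0\le\Gamma\le n$. We shall prove that every configuration satisfies
$$\mathcal D-\varepsilon\Gamma\ge nH(s)-\varepsilon n.\tag{7}$$

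This implies Theorem 3. Indeed, if $f,g$ are both strongly convex, they belong to a configuration for some $\kappa$, and we let $\varepsilon\to0$ using (F4). In general, add $\eta|z|^2$ to both functions and let $\eta\to0$.

The quantities $\mathcal D$ and $\Gamma$ are unchanged by the following operations:

- translating $X$, or $Y$, or the pair $(f,g)$;
- adding constants to $f$ or $g$;
- adding a linear function to $f$ and subtracting it from $g$;
- making one invertible linear change of variables in all the data.

The last invariance uses $1-2s+\delta=0$.

### Step 1. The functional $\mathcal D-\varepsilon\Gamma$ attains its minimum

Normalize so that $\Lambda=I$, the functions $f,g$ and their gradients vanish at $0$, and $X,Y$ are centered. The normalized tuples $(f,g,F,G)$ form a compact set, with $C^1_{\rm loc}$ convergence for the functions. They satisfy $|z|^2/2\le W\le\kappa|z|^2/2$.

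On this set $h(Z)$ and $\Gamma$ are continuous, and the laws of $U_1,U_2$ are $\mathcal W_2$-continuous. These laws have densities, because $U_1,U_2$ are bi-Lipschitz images of $Z$.

The laws of $AX_0$, with $X_0$ isotropic log-concave and $A$ a matrix of Hilbert–Schmidt norm $1$, form a $\mathcal W_2$-compact set by (F3). Thus (F4) and homogeneity give
$$\mathcal C(U_1,X)\ge c\sqrt{\operatorname{tr}\operatorname{Cov}X}$$
uniformly over normalized configurations, and likewise for $(U_2,Y)$.

The independent coupling gives $S(X,Y)\ge\frac12(h(X)+h(Y))$. Also $h(X)\le\frac12\log\det\operatorname{Cov}X+C$. Therefore
$$\mathcal D\ge-C+\delta\sum_{\Sigma=\operatorname{Cov}X,\ \operatorname{Cov}Y}\Big(c\sqrt{\operatorname{tr}\Sigma}-\tfrac14\log\det\Sigma\Big).$$

Along a minimizing sequence, both covariance matrices thus stay in a compact set of positive definite matrices. By (F3), we may assume that the densities $p_j,\tilde p_j$ of $X_j,Y_j$ are uniformly bounded and converge in $L^1$ to log-concave densities $p,\tilde p$ of some $X,Y$. Moments and entropies converge too. It remains to show that $\liminf S(X_j,Y_j)\ge S(X,Y)$.

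Let $\pi$ be a coupling of $X,Y$ for which the sum has a density $q$ of finite entropy. The measure
$$\min(1,p_j/p)(x)\,\min(1,\tilde p_j/\tilde p)(y)\,d\pi(x,y)$$
has mass $1-\eta_j\to1$, and its marginals are dominated by $p_j,\tilde p_j$. Complete it to a coupling of $X_j,Y_j$ by adding $\eta_j$ times the product of the normalized residual marginals. (Nothing is added if $\eta_j=0$.)

The sum now has density $q_j'+\eta_jq_j''$. Here $q_j'\le q$, $q_j'\to q$ in $L^1$, and $q_j''$ is a probability density bounded by $C/\eta_j$. By concavity, its entropy is at least
$$-\int q_j'\log q_j'+(1-\eta_j)\log(1-\eta_j)+\eta_j\log(\eta_j/C).$$
Since $-q_j'\log q_j'\ge-q\log_+q$, Fatou's lemma shows that the lower limit is at least $h(q)$. Hence a minimizer exists.

From now on we work with a minimizer, renormalized so that **$Z$ is isotropic** and $X,Y$ are centered. Then $\Lambda\le I$. Let $P$ be the matrix of Proposition 4. For $e\ne0$ put
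$$\sigma_X(e)=\sqrt{\operatorname{Var}\langle e,X\rangle},\qquad m_X(e)=\nabla\sigma_X(e)=\frac{(\operatorname{Cov}X)e}{\sigma_X(e)},$$
and similarly for $Y$.

### Step 2. Choice of a direction

**Claim.** *Either $\Lambda=I$, $\nabla^2f=F$ and $\nabla^2g=G$, or there are $a\in[0,1]$ and a unit vector $e$ such that*
$$\langle\Lambda e,e\rangle<1,\qquad\big\langle(P-aI)e,\ m_X(e)-m_Y(e)\big\rangle=0.\tag{8}$$

Let $\mathcal G=\ker(I-\Lambda)$. For a unit vector $e\in\mathcal G$, (F2) gives
$$1=\operatorname{Var}\langle e,Z\rangle\le\mathbb E\langle(\nabla^2W)^{-1}e,e\rangle\le\langle\Lambda^{-1}e,e\rangle=1.$$
Thus $(\nabla^2W-\Lambda)e=0$ almost everywhere. The summands $\nabla^2f-F$ and $\nabla^2g-G$ are positive semidefinite, so each annihilates $e$. Hence
$$\partial_ef=\langle Fe,z\rangle+\text{const},\qquad\partial_eg=\langle Ge,z\rangle+\text{const},\qquad\partial_eW=\langle e,z\rangle,\tag{9}$$
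where the last formula uses $\mathbb E\,\partial_eW=0$. Consequently, for $e\in\mathcal G$,
$$P^Te=Fe,\qquad Pe=\mathbb E[\nabla f\,\partial_eW]=\mathbb E[\nabla^2f\,e]=Fe.\tag{10}$$

Let $\mathcal G_0$ be the largest $P$-invariant subspace of $\mathcal G$, and let $V=\mathcal G_0^\perp$. If $V=\{0\}$, the first alternative holds by (9).

Suppose $V\ne\{0\}$. By (10), $\mathcal G_0$ is invariant under $F$, $G$ and $P^T$. So $V$ is $P$-invariant. By (9), each of $f,g$ is the sum of a function on $\mathcal G_0$ and a function on $V$. The two components of $Z$ are therefore independent, and $P|_V$ is the matrix of Proposition 4 for the functions on $V$. It has an eigenvalue $a+ib$ with $a\in[0,1]$.

If $b=0$, take a unit eigenvector $e\in V$. It is not in $\mathcal G$, since otherwise its span would lie in $\mathcal G_0$. So (8) holds.

If $b\ne0$, there is a real invariant plane $\Pi$ on which $P=aI+bJ$ with $J^2=-I$. No nonzero $e\in\Pi$ belongs to $\mathcal G$. Otherwise (10) would give $\langle Pe,e'\rangle=\langle e,Pe'\rangle$ for $e'\in\Pi$ orthogonal to $e$. Then $P|_\Pi$ would be symmetric and would have real eigenvalues.

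Fix $e_0\in\Pi\setminus\{0\}$. The closed curve $e_\theta=\cos\theta\,e_0+\sin\theta\,Je_0$ has derivative $Je_\theta$. At a maximum point of $\theta\mapsto\sigma_X(e_\theta)-\sigma_Y(e_\theta)$,
$$\langle Je_\theta,\ m_X(e_\theta)-m_Y(e_\theta)\rangle=0.$$
Normalizing $e_\theta$ gives (8). This proves the claim.

### Step 3. A direction satisfying (8) contradicts minimality

Assume (8), and abbreviate $\sigma_X=\sigma_X(e)$, $m_X=m_X(e)$, and likewise for $Y$. For small $t>0$ we construct two configurations, indexed by $\pm$. We write $\operatorname{Av}$ for the average over the two signs.

**Splitting $Z$.** Put $\zeta(z)=\langle e,z\rangle$ and $r_\pm=\mp t\zeta+\frac12t^2\zeta^2$. Define
$$\begin{aligned}f_\pm&=f+ar_\pm,&F_\pm&=F+at^2e\otimes e,\\ g_\pm&=g+(1-a)r_\pm,&G_\pm&=G+(1-a)t^2e\otimes e.\end{aligned}$$
The conditions defining a configuration are preserved, because $a\in[0,1]$ and $\kappa\ge1$.

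Let $\mu$ be the law of $Z$. We have $|e^{u-u^2/2}-1-u|\le C|u|^3$ for all real $u$. So the density $\rho_\pm$ of $Z_\pm$ with respect to $\mu$ satisfies
$$\rho_\pm=1\pm t\zeta+O(t^3)\ \text{ in }L^2(\mu),\qquad\log\rho_\pm=\pm t\zeta-\tfrac12t^2\zeta^2+O(t^3).$$
It follows that $\mathbb E_\mu[\rho_\pm\log\rho_\pm]=\frac12t^2+O(t^3)$ and $\operatorname{Av}\operatorname{Cov}Z_\pm=I-t^2e\otimes e+O(t^3)$. Hence
$$\operatorname{Av}h(Z_\pm)=h(Z)-\tfrac12t^2+O(t^3),\tag{11}$$
$$\operatorname{Av}\Gamma_\pm=\Gamma+t^2\big(1-\langle\Lambda e,e\rangle\big)+O(t^3).\tag{12}$$
If $\hat Z$ is the equal mixture of $Z_+$ and $Z_-$, then (F2) gives
$$\mathcal W_2(\hat Z,Z)=O(t^3).\tag{13}$$

**Splitting $X$ and $Y$.** Let $p$ be the density of $X$, and put $\xi(x)=\langle e,x\rangle/\sigma_X$. Choose $b_t$ so that $\vartheta_t=\tanh(t(\xi-b_t))$ has mean zero under $p$. The function $b\mapsto t^{-1}\mathbb E\tanh(t(\xi(X)-b))$ is decreasing and tends pointwise to $-b$. So $b_t\to0$, and $\vartheta_t/t\to\xi$ in $L^4(p)$.

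Let $X_\pm$ have density $(1\pm\vartheta_t)p$. These densities are log-concave, because $1\pm\tanh u=2/(1+e^{\mp2u})$ is log-concave. Their average is exactly $p$, and
$$\mathbb EX_\pm=\pm t\,m_X+o(t),\qquad\sigma_{X_\pm}(e)\to\sigma_X.$$
Define $Y_\pm$ in the same way.

For $|r|\le1$ let $\Phi(r)=\operatorname{Av}(1\pm r)\log(1\pm r)$. Then $\frac12r^2\le\Phi(r)\le\frac12r^2+Cr^4$. For probability densities $q_\pm=(1\pm r)q$ of finite entropy,
$$h(q)=\operatorname{Av}h(q_\pm)+\int\Phi(r)\,q.\tag{14}$$
In particular,
$$\operatorname{Av}h(X_\pm)=h(X)-\tfrac12t^2+o(t^2),\qquad\operatorname{Av}h(Y_\pm)=h(Y)-\tfrac12t^2+o(t^2).\tag{15}$$

**The term $S$.** Take any couplings of $(X_+,Y_+)$ and $(X_-,Y_-)$ whose sums have densities $q_\pm$ of finite entropy. Their equal mixture is a coupling of $(X,Y)$ whose sum has density $q=\operatorname{Av}q_\pm$. Write $q_\pm=(1\pm r)q$. Then
$$\int r\zeta\,q=t(\sigma_X+\sigma_Y)+o(t),\qquad\int\zeta^2q\le(\sigma_X+\sigma_Y)^2,$$
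and the error term does not depend on the couplings. By Cauchy–Schwarz, $\int r^2q\ge t^2+o(t^2)$. Now (14) yields
$$\operatorname{Av}S(X_\pm,Y_\pm)\le S(X,Y)-\tfrac12t^2+o(t^2).\tag{16}$$

**The terms $\mathcal C$.** Put $u=f+\varepsilon W$. Up to a constant vector,
$$U_{1,\pm}=\nabla u(Z_\pm)+(a+\varepsilon)t^2\zeta(Z_\pm)\,e.$$
Since $a+\varepsilon\ge0$, Cauchy–Schwarz gives
$$\mathcal C(U_{1,\pm},X_\pm)\le\mathcal C(\nabla u(Z_\pm),X_\pm)+(a+\varepsilon)t^2\sigma_X+o(t^2).$$

Next, $\mathbb E\nabla u(Z_\pm)=\mathbb E\nabla u(Z)\pm t(P+\varepsilon I)e+O(t^3)$. Mix optimal couplings for the two signs. The law of total covariance gives
$$\mathcal C(\nabla u(\hat Z),X)\ge\operatorname{Av}\mathcal C(\nabla u(Z_\pm),X_\pm)+t^2\langle(P+\varepsilon I)e,m_X\rangle+o(t^2).$$
Because $\nabla u$ is Lipschitz, (13) and (F4) show that the left side is $\mathcal C(U_1,X)+O(t^3)$. Using $\langle e,m_X\rangle=\sigma_X$, we obtain
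$$\operatorname{Av}\mathcal C(U_{1,\pm},X_\pm)\le\mathcal C(U_1,X)-t^2\langle(P-aI)e,m_X\rangle+o(t^2).\tag{17}$$
For $g$, the matrix $P$ is replaced by $I-P$ and $a$ by $1-a$. Thus
$$\operatorname{Av}\mathcal C(U_{2,\pm},Y_\pm)\le\mathcal C(U_2,Y)+t^2\langle(P-aI)e,m_Y\rangle+o(t^2).\tag{18}$$

**Summing up.** The $t^2$ terms in (17) and (18) cancel by (8). The contributions of (16), (15) and (11) to $\mathcal D$ sum to $t^2(-\frac12+s-\frac\delta2)=0$. So $\operatorname{Av}\mathcal D_\pm\le\mathcal D+o(t^2)$. With (12), this gives
$$\operatorname{Av}(\mathcal D_\pm-\varepsilon\Gamma_\pm)\le\mathcal D-\varepsilon\Gamma-\varepsilon t^2\big(1-\langle\Lambda e,e\rangle\big)+o(t^2).$$
For small $t$ this contradicts minimality.

### Step 4. The quadratic case

The minimizer must therefore satisfy the first alternative of the claim. So $Z$ is standard Gaussian. After a rotation, $F=\operatorname{diag}(\lambda_i)$ and $G=\operatorname{diag}(1-\lambda_i)$ with $\lambda_i\in[0,1]$.

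Let $\Psi,\tilde\Psi$ be the increasing triangular (Knothe) maps from $Z$ to $X$ and to $Y$. The one-dimensional conditional laws involved are log-concave. Hence $\Psi_i,\tilde\Psi_i$ are $C^1$ in $z_i$, with positive derivatives $a_i=\partial_i\Psi_i$ and $b_i=\partial_i\tilde\Psi_i$.

Gaussian integration by parts gives $\mathbb Ea_i=\mathbb E[Z_i\Psi_i(Z)]<\infty$, and likewise for $b_i$. Therefore
$$\mathcal C(U_1,X)+\mathcal C(U_2,Y)\ge\sum_i\mathbb E[\lambda_ia_i+(1-\lambda_i)b_i].$$
Triangular changes of variables give
$$h(X)=h(Z)+\sum_i\mathbb E\log a_i,\qquad h(Y)=h(Z)+\sum_i\mathbb E\log b_i,$$
$$S(X,Y)\ge h\big((\Psi+\tilde\Psi)(Z)\big)=h(Z)+\sum_i\mathbb E\log(a_i+b_i).$$
All these logarithms are integrable, since $a_i,b_i$ are integrable and $h(X),h(Y)$ are finite. The terms $h(Z)$ cancel in $\mathcal D$, leaving
$$\mathcal D\ge\sum_i\mathbb E\Big[\log(a_i+b_i)-s\log(a_ib_i)+\delta\big(\lambda_ia_i+(1-\lambda_i)b_i-1\big)\Big].$$

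Each bracket is at least $H(s)$. By symmetry, suppose $a_i\le b_i$. Then $\lambda_ia_i+(1-\lambda_i)b_i-1\ge\log a_i$, so the bracket is at least
$$\log(a_i+b_i)-(1-s)\log a_i-s\log b_i.$$
This is at least $H(s)$ by the weighted arithmetic–geometric mean inequality.

Thus $\mathcal D\ge nH(s)$ at the minimizer. Since $\Gamma\le n$, this proves (7) and Theorem 3. ∎

## 5. Convex bodies

### Proof of Theorem 1

For $j\ge1$ put
$$f_j(z)=j\operatorname{dist}(z,K)^2+\frac{|z|^2}{j},\qquad\tilde g_j(z)=j\operatorname{dist}(z,L)^2+\frac{|z|^2}{j}.$$
These functions are strongly convex and have Lipschitz gradients. Let
$$I_j(v)=\int e^{-f_j(z)-\tilde g_j(z-v)}\,dz.$$
The functions $e^{-f_j}$ and $e^{-\tilde g_j}$ are bounded by $1$ and converge in $L^1$ to $\mathbf 1_K$ and $\mathbf 1_L$. Hence $I_j(v)\to|K\cap(L+v)|$ uniformly in $v$.

Each $I_j$ is positive, is $C^1$, and vanishes at infinity. Let $v_j$ be a maximum point, so that $I_j(v_j)\to M:=M(K,L)$. Apply Theorem 3 with $f=f_j$ and $g=\tilde g_j(\cdot-v_j)$, taking $X$ uniform on $K$ and $Y$ uniform on $L+v_j$.

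The condition $\nabla I_j(v_j)=0$ says that $\mathbb E\nabla g(Z)=0$. The full area measure is centered, that is, $\mathbb E\nabla W(Z)=0$. So $\mathbb E\nabla f(Z)=0$ as well.

In any coupling, convexity gives
$$\langle\nabla f(Z),X\rangle\le\langle\nabla f(Z),Z\rangle+f(X)-f(Z),$$
and similarly for $g$ and $Y$. We also have $\mathbb E\langle\nabla W(Z),Z\rangle=n$ and $h(Z)=\mathbb EW(Z)+\log I_j(v_j)$. The bracket in Theorem 3 is therefore at most
$$\log I_j(v_j)+\mathbb Ef(X)+\mathbb Eg(Y)=\log I_j(v_j)+O(1/j).$$
Finally, $S(X,Y)\le\log|K+L|$, $h(X)=\log|K|$ and $h(Y)=\log|L|$. Letting $j\to\infty$ gives
$$|K+L|\,M^{2s-1}\ge e^{nH(s)}\,(|K||L|)^s\tag{19}$$
for $s\in(\frac12,1)$. By continuity it also holds for $s=\frac12$.

Put $m=M^{1/n}$ and $b=(|K||L|/M)^{1/n}$, so that $b\ge m$. Taking $s=b/(m+b)$ in (19), we obtain
$$|K+L|^{1/n}\ge\Big(\frac m{1-s}\Big)^{1-s}\Big(\frac bs\Big)^s=m+b.\qquad∎$$

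### Proof of Corollary 2

Write $k=|K|^{1/n}$, $l=|L|^{1/n}$ and $\mathcal A=\mathcal A(K,L)$. By symmetry, assume $k\le l$. For $L_0=(k/l)L$ we have $M(K,L_0)=|K|(1-\mathcal A/2)$. Theorem 1 gives
$$|K+L_0|^{1/n}\ge2k\cosh\Big(\frac{\log(1-\mathcal A/2)}n\Big)\ge2k\Big(1+\frac{\mathcal A^2}{8n^2}\Big).$$
Since $K+L=(K+L_0)+(1-k/l)L$, the Brunn–Minkowski inequality yields
$$|K+L|^{1/n}\ge k+l+2k\,\frac{\mathcal A^2}{8n^2}.$$
As $2k\ge(k+l)\gamma^{-1/n}$, this proves (1) with $C_n=8n^2$.

For the lower bound, let $n\ge2$ and $j=\lfloor n/2\rfloor$. Take
$$K=[0,1]^n,\qquad L=[0,e^{(n-j)t}]^j\times[0,e^{-jt}]^{n-j}.$$
Both bodies have volume $1$. As $t\downarrow0$,
$$\mathcal A=2j(n-j)t+O(t^2),\qquad\tfrac12|K+L|^{1/n}=1+\tfrac18j(n-j)t^2+O(t^4).$$
So (1) forces $C_n\ge32j(n-j)$. This equals $8n^2$ for even $n$ and $8(n^2-1)$ for odd $n$. ∎
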